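\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{cond}{Condition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Prescribing the spectrum of the universal cover\\ of a closed negatively curved manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
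We consider the Laplacian on the universal cover of a closed manifold of negative sectional curvature and show that its spectrum need not be a half-line. In every dimension $n\geq2$, and under arbitrarily tight pinching, any finite union of compact intervals of positive length is, after a translation, exactly the lowest part of such a spectrum. The intervals are the bands of an effective operator over the fundamental group. Without pinching we obtain gaps $(a,b)$ for which $b/a$ approaches the ratio of the first two Dirichlet eigenvalues of a Euclidean ball. We also show that $b/a<268$ for every gap of every Hadamard manifold.
\end{abstract}

\tableofcontents

\section{Introduction}
The spectrum of the Laplacian on hyperbolic space $\Hy^n$ is the half-line $[\Lambda,\infty)$, where
\[
 \Lambda:=(n-1)^2/4 .
\]
Several features of this example survive in variable negative curvature. The spectrum of a Hadamard manifold with curvature bounded away from zero has a positive bottom~\cite{McK}. Its essential spectrum is a half-line if the curvature tends to a constant at infinity~\cite{Don}, and the spectrum of a homogeneous Hadamard manifold is a half-line as well~\cite{BP}. For the universal cover of a closed negatively curved manifold, the long-time behaviour of the heat kernel has the same form as on $\Hy^n$~\cite{LL}, and the spectrum is a locally finite union of closed intervals~\cite{Sun,BS}.

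The last result leaves open whether there can be more than one interval, and more generally which unions of intervals occur. Covering manifolds with spectral gaps have been constructed in many ways~\cite{DH,Post,LP,Khr,ST}, but these constructions do not respect negative curvature. We know of no earlier example of a gap on the universal cover of a closed negatively curved manifold.

In this paper we give such examples in all dimensions and solve the inverse problem near the bottom of the spectrum: the number of bands and both ends of each band can be chosen freely. The earlier work is compared with ours at the end of Section~\ref{sect:results}.

All manifolds are smooth and connected, of dimension $n\geq 2$. For a complete Riemannian manifold $(X,g)$ we write $H=-\Delta_g$ for the self-adjoint Laplacian on $L^2(X)$, $q(u)=\norm{\ud u}^2$ for its form and $\sigma(g)$ for its spectrum. The space $C_c^\infty(X)$ is a core for both $H$ and $q$. A \emph{gap} is a bounded component of $\R\setminus\sigma(g)$. If $g$ is a metric on a closed manifold, then $\tilde g$ is its lift to the universal cover. We will use McKean's inequality~\cite{McK}: if $X$ is complete and simply connected with $\sec\leq-\kappa<0$, then
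\begin{equation}\label{eq:McKean}
 \sigma(g)\subset[\kappa\Lambda,\infty).
\end{equation}

The construction separates three length scales. On the first, we enlarge the hyperbolic metric by a factor close to one on a big ball. The curvature hardly changes, but the ball acts as a potential well and binds a state below $\Lambda$. On the second scale, we repeat this well at equal distances along a geodesic. The bound state then spreads into a band, whose position is governed by the depth of the well and whose width is governed by the spacing. On the third scale, we wrap finitely many such chains around closed geodesics with very wide tubular neighbourhoods in a closed hyperbolic manifold. The spacing has to equal the length of the closed geodesic. We make this length a free parameter by stretching the tube, by an amount that varies slowly with the distance from its core.

The spectrum of the universal cover is then close to the union of the bands of the chains. Closeness alone does not exclude small additional gaps, since each chain interacts with infinitely many others. To exclude them we identify the low-energy part of $H$ with an effective operator, a $k\times k$ matrix over the reduced $C^*$-algebra of the fundamental group, where $k$ is the number of chains. The spectrum of this operator cannot have more than $k$ components.

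\section{Main results}\label{sect:results}
Our main theorem prescribes the low spectrum exactly.

\begin{thm}\label{thm:main}
For every $n\geq2$ and $\eps\in(0,1)$ there are constants $\delta,\kappa>0$ with the following property. Let $K\subset[1,1+\delta]$ be a non-empty finite union of compact intervals of positive length. Then there is a closed Riemannian $n$-manifold $(M,g)$ such that
\[
 -\kappa(1+\eps)\leq\sec_g\leq-\kappa(1-\eps)
 \qquad\text{and}\qquad
 \sigma(\tilde g)\cap[0,1+2\delta]=K .
\]
\end{thm}

As a smooth manifold, $M$ is a finite cover of a closed hyperbolic manifold that depends only on $n$. The cover depends on $K$. Since the spectrum is unbounded above, a set $K$ with $k$ components produces at least $k$ gaps. By scaling, the short window $[1,1+\delta]$ can be traded for a shift in energy.

\begin{cor}
Let $K\subset[0,D]$ be a non-empty finite union of compact intervals of positive length and let $E\geq D/\delta$. Then there is a closed $n$-manifold $(M,g)$ with $-E\kappa(1+\eps)\leq\sec_g\leq-E\kappa(1-\eps)$ and
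\[
 \sigma(\tilde g)\cap[0,(1+2\delta)E]=K+E .
\]
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:main} to $1+E^{-1}K$ and divide the metric by $E$.
\end{proof}

Apart from the question of isolated points, no other sets can occur.

\begin{cor}\label{cor:char}
Let $K\subset[1,1+\delta]$ be non-empty, compact and without isolated points. Then $K=\sigma(\tilde g)\cap[0,1+2\delta]$ for some closed negatively curved $n$-manifold $(M,g)$ if and only if $K$ is a finite union of intervals.
\end{cor}
\begin{proof}
One direction is Theorem~\ref{thm:main}. For the other, $\Gamma=\pi_1(M)$ is torsion-free and word-hyperbolic, so the traces of non-zero projections over $C_r^*(\Gamma)$ are at least one (see fact~(T) in Section~\ref{sect:eff}). Whenever these traces have a positive lower bound, a compact interval meets only finitely many gaps of $\sigma(\tilde g)$~\cite{Sun,BS}.
\end{proof}

The gaps prescribed in Theorem~\ref{thm:main} are short compared with their distance from zero. If the pinching condition is dropped, the gaps can take up almost all of a long energy range. Let $\beta_1<\beta_2<\cdots$ be the distinct Dirichlet eigenvalues of the unit ball in $\R^n$.

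\begin{thm}\label{thm:wide}
For all $n\geq2$, $N\geq1$ and $\eta>0$ there is a closed $n$-manifold $(M,g)$ with $\sec_g<0$ such that
\[
 \sigma(\tilde g)\cap[0,\beta_{N+1}-\eta]\subset\bigcup_{j=1}^N(\beta_j-\eta,\beta_j+\eta),
\]
and each of these $N$ intervals meets $\sigma(\tilde g)$.
\end{thm}

On the other hand, non-positive curvature does restrict the gaps, even in the absence of a group action.

\begin{prop}\label{prop:upper}
Let $(X,g)$ be complete and simply connected with $\sec_g\leq0$, and let $\lambda_0=\min\sigma(g)$. Every gap $(a,b)$ satisfies
\[
 b\leq\lambda_0+27\pi^2a .
\]
\end{prop}

Thus the supremum of $b/a$, over all gaps of universal covers of closed negatively curved $n$-manifolds, lies between $\beta_2/\beta_1$ and $1+27\pi^2<268$. In particular, Theorem~\ref{thm:main} cannot hold with arbitrarily large $\delta$. We do not determine the best constants. Nor do we decide whether $\tilde g$ can have an $L^2$-eigenvalue, which is the reason for excluding isolated points in Corollary~\ref{cor:char}.

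Gaps for periodic metrics go back to Davies and Harrell~\cite{DH}, who used conformally flat metrics. Post~\cite{Post} and Lled\'o and Post~\cite{LP} obtained any finite number of gaps, for abelian and for residually finite covering groups, by nearly decoupling the fundamental domains. Khrabustovskyi~\cite{Khr} constructed $\Z^n$-periodic manifolds whose first gaps are close to given intervals. Schoen and Tran~\cite{ST} obtained any finite number of gaps on arbitrary non-compact coverings, as well as examples with bounded curvature. None of these works controls the sign of the sectional curvature. Theorem~\ref{thm:main} adds this control, in its strongest form short of constant curvature, and prescribes the bands exactly.

In negative curvature, Lott~\cite{Lott} found pinched manifolds of finite volume with infinitely many gaps in the essential spectrum. These manifolds are not simply connected, and the gaps come from their cusps. Hadamard manifolds whose curvature tends to $-\infty$ have discrete spectrum~\cite{DL}, but they have no compact quotients.

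Several of our tools are adapted from other settings. The reduction to one state per well is the method of Helffer and Sj\"ostrand~\cite{HS}, extended to infinitely many wells by Carlsson~\cite{Car}. Its combination with group $C^*$-algebras appears, for magnetic Schr\"odinger operators, in~\cite{MS,KMS}. Slow modifications of a hyperbolic metric inside a large tube or ball are due to Gromov and Thurston~\cite{GT} and to Farrell and Jones~\cite{FJ}. Passing from approximate to exact spectral data by a topological argument follows Colin de Verdi\`ere's prescription of eigenvalues on closed manifolds~\cite{CdV}.

\section{Bands on covering manifolds}
\subsection{Tubes in closed hyperbolic manifolds}
Let $\gamma$ be a loxodromic isometry of $\Hy^n$ with translation length $\ell_\gamma$. We use Fermi coordinates $(z,\rho,\omega)\in\R\times[0,\infty)\times S^{n-2}$ about its axis, with $z$ normalised so that
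\[
 \gamma(z,\rho,\omega)=(z+1,\rho,O\omega),\qquad O\in\mathrm{O}(n-1).
\]
For $\ell>0$ set
\begin{equation}\label{eq:hl}
 h_\ell:=\ell^2\cosh^2\!\rho\;\ud z^2+\ud\rho^2+\sinh^2\!\rho\;g_{S^{n-2}} .
\end{equation}
The last term is absent for $n=2$. The original hyperbolic metric is $h_{\ell_\gamma}$. Every $h_\ell$ is isometric to it, and $\gamma$ is an isometry of $h_\ell$ with translation length $\ell$. Put $T_L:=\{\rho\leq L\}$.

\begin{lem}\label{lem:tubes}
For every $n\geq2$ there are a closed hyperbolic manifold $M_0=\Hy^n/\Gamma_0$ and an element $\gamma\in\Gamma_0$ such that, for all $k$ and $L$, some finite cover of $M_0$ contains $k$ pairwise disjoint, isometrically embedded lifts of the tube $T_L/\langle\gamma\rangle$.
\end{lem}
\begin{proof}
By Millson~\cite{Mil} there is a closed hyperbolic $n$-manifold with positive first Betti number. Let $\Gamma_0$ be its fundamental group and $\varpi\colon\Gamma_0\to\Z$ a non-zero homomorphism. Since $\Gamma_0$ is not cyclic, $\ker\varpi$ contains a non-trivial element. The stabiliser of its axis is an infinite cyclic group $\langle\gamma\rangle$. This group is the centraliser of $\gamma$, and $\varpi(\gamma)=0$ because $\Z$ is torsion-free.

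We first embed one tube, using the standard argument for the separability of centralisers (cf.~\cite{Long}). As $T_L/\langle\gamma\rangle$ is compact, the elements $s\in\Gamma_0\setminus\langle\gamma\rangle$ with $sT_L\cap T_L\neq\varnothing$ form finitely many double cosets $\langle\gamma\rangle s_i\langle\gamma\rangle$. The commutators $[s_i,\gamma]$ are non-trivial. Finitely generated linear groups are residually finite, so there is a normal subgroup $\Gamma'$ of finite index containing none of these commutators. The group $\Gamma_1:=\langle\gamma\rangle\Gamma'$ contains no $s_i$, for otherwise $s_i$ would commute with $\gamma$ modulo $\Gamma'$. Hence $\Gamma_1$ misses all the double cosets, and $T_L/\langle\gamma\rangle$ embeds in $\Hy^n/\Gamma_1$.

Now $\varpi(\Gamma_1)=m\Z$ for some $m\geq1$. The subgroup $\Gamma_1\cap\varpi^{-1}(km\Z)$ is normal of index $k$ in $\Gamma_1$ and contains $\gamma$. In the corresponding cover the embedded tube has $k$ disjoint lifts.
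\end{proof}

Fix a smooth function $\xi\colon\R\to[0,1]$ that equals $1$ on $(-\infty,\frac12]$ and $0$ on $[\frac34,\infty)$. Let $h_{\ell,L}$ be the metric obtained from~\eqref{eq:hl} by replacing the constant $\ell$ with $\ue^{\psi(\rho)}$, where
\[
 \psi(\rho):=\log\ell_\gamma+\xi(\rho/L)\log(\ell/\ell_\gamma).
\]
It is $\gamma$-invariant, equals $h_\ell$ for $\rho\leq L/2$, and equals the original metric for $\rho\geq3L/4$.

\begin{lem}\label{lem:stretch}
As $L\to\infty$, the sectional curvatures of $h_{\ell,L}$ are $-1+O(1/L)$, uniformly for $\ell$ in compact subsets of $(0,\infty)$.
\end{lem}
\begin{proof}
The metric is a doubly warped product with warping functions $\sinh\rho$ and $\ue^{\psi}\cosh\rho$. Its curvature operator is diagonal in the natural frame, so the sectional curvatures are convex combinations of
\[
 -1,\qquad -1-2\psi'\tanh\rho-\psi''-(\psi')^2,\qquad -1-\psi'\coth\rho .
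\]
The functions $\psi'$ and $\psi''$ are $O(1/L)$ and vanish for $\rho\leq L/2$.
\end{proof}

\subsection{Localisation and effective operators}\label{sect:eff}
We call a family of complete metrics $g_p$ on $X$ \emph{continuous} if $g_p(v,v)/g_{p_0}(v,v)\to1$ as $p\to p_0$, uniformly in the non-zero tangent vectors $v$. The min--max values of the Laplacians are then continuous in $p$, as one sees from the Rayleigh quotient. We also need continuity of band edges.

\begin{lem}\label{lem:cont}
Let $g_p$ be a continuous family. Suppose that, for all $p$, the spectrum $\sigma(g_p)$ meets $[a,b]$ and contains neither $a$ nor $b$. Then the minimum and the maximum of $\sigma(g_p)\cap[a,b]$ are continuous in $p$.
\end{lem}
\begin{proof}
The form domains of the operators $H_p$ are a single Hilbert space $V$, with equivalent norms. Represent the forms $q_p(u)+\norm{u}_{L^2(g_p)}^2$ and $\norm{u}_{L^2(g_p)}^2$ by bounded self-adjoint operators $A_p$ and $B_p$ on $V$. These depend norm-continuously on $p$, and $A_p$ is positive and invertible. The restriction of $(H_p+1)^{-1}$ to $V$ is $A_p^{-1}B_p$, so $(H_p+1)^{-1}$ has the same spectrum as $A_p^{-1/2}B_pA_p^{-1/2}$. The spectrum of a norm-continuous family of bounded self-adjoint operators is continuous in the Hausdorff distance, and the claim follows.
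\end{proof}

Spectra of different manifolds will be compared by means of partitions of unity of the following kind.

\begin{cond}\label{cond:part}
The smooth functions $\chi_0$ and $\chi_i$, $i\in I$, on the complete manifold $(X,g)$ satisfy:
\begin{itemize}
\item $\chi_0^2+\sum_{i\in I}\chi_i^2=1$, and the supports of the $\chi_i$ with $i\in I$ are pairwise disjoint and locally finite;
\item $\abs{\ud\chi_i}\leq\theta$ and $\abs{\Delta\chi_i}\leq\theta$ for all $i\in I\cup\{0\}$;
\item for each $i\in I\cup\{0\}$, a neighbourhood of $\supp\chi_i$ is isometric to an open subset of a complete manifold $(X_i,g_i)$, the \emph{model} for $\chi_i$.
\end{itemize}
\end{cond}

\begin{exm}\label{ex:part}
Fix a smooth function $\vartheta\colon\R\to[0,\frac\pi2]$ equal to $0$ on $(-\infty,1]$ and to $\frac\pi2$ on $[2,\infty)$. Let $S\geq1$. Suppose that $X$ contains a locally finite family of disjoint closed sets $\{r_i\leq2S\}$, where $r_i$ is the hyperbolic distance to a point or to a geodesic, and that $g$ is the hyperbolic metric near $\{S\leq r_i\leq2S\}$. Put $\chi_i:=\cos\vartheta(r_i/S)$ and $\chi_0:=\sin\vartheta(r_i/S)$ on $\{r_i\leq 2S\}$, and extend these functions by $0$ and $1$ respectively. Since $\abs{\Delta r_i}\leq2(n-1)$ on $\{S\leq r_i\leq 2S\}$, the first two requirements hold with $\theta=C_n/S$. We call this the \emph{standard partition at scale $S$}.
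\end{exm}

\begin{lem}\label{lem:loc}
Under Condition~\ref{cond:part}, every $\lambda\in\sigma(g)$ satisfies
\begin{equation}\label{eq:loc}
 \dist\Big(\lambda,\bigcup_{i\in I\cup\{0\}}\sigma(g_i)\Big)\leq3\theta\,(1+\sqrt\lambda).
\end{equation}
Moreover, for all $u\in C_c^\infty(X)$,
\begin{equation}\label{eq:IMS}
 q(u)\geq\sum_{i\in I\cup\{0\}}q(\chi_iu)-2\theta^2\norm{u}^2 .
\end{equation}
\end{lem}
\begin{proof}
Each point lies in the supports of at most two of the functions. Hence~\eqref{eq:IMS} follows from the identity
\[
 \sum_iq(\chi_iu)=q(u)+\int_X\sum_i\abs{\ud\chi_i}^2\abs{u}^2 .
\]
For~\eqref{eq:loc}, let $D$ be its left-hand side. Given $s>0$, choose $u\in C_c^\infty(X)$ with $\norm{u}=1$ and $\norm{(H-\lambda)u}\leq s$. Then $\norm{\ud u}^2\leq\lambda+s$. Regarding $\chi_iu$ as a function on $X_i$, we have $\norm{(H-\lambda)\chi_iu}\geq D\norm{\chi_iu}$. Since
\[
 (H-\lambda)\chi_iu=\chi_i(H-\lambda)u-2\langle\ud\chi_i,\ud u\rangle-(\Delta\chi_i)u,
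\]
summing the squares gives $D\leq s+\sqrt2\,\theta\,(2\sqrt{\lambda+s}+1)$. Now let $s\to0$.
\end{proof}

We turn to the effective operator. For a discrete group $\Gamma$, let $\mathcal A$ be the norm closure of the finitely supported right convolution operators on $\ell^2(\Gamma)\otimes\C^k$. This is the algebra of $k\times k$ matrices over $C_r^*(\Gamma)$. It carries the faithful trace
\[
 \tau(A)=\sum_{j=1}^k\langle\delta_e\otimes e_j,A\,\delta_e\otimes e_j\rangle,\qquad\tau(1)=k .
\]
We use the following theorem of Puschnigg~\cite{Pus}. It also follows from the Baum--Connes conjecture for hyperbolic groups~\cite{MY}, together with Atiyah's $L^2$-index theorem.
\begin{itemize}
\item[(T)] If $\Gamma$ is torsion-free and word-hyperbolic, then $\tau(p)\in\Z$ for every projection $p\in\mathcal A$.
\end{itemize}

\begin{prop}\label{prop:eff}
Let $X$ be the universal cover of a closed negatively curved manifold, with deck group $\Gamma$. Let $E<E'$, where $E$ is not in the spectrum of $H$. Suppose that there are $v_1,\dots,v_k\in C_c^\infty(X)$ and $C>0$ such that
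\begin{equation}\label{eq:rank}
 q(u)+C\sum_{j=1}^k\sum_{s\in\Gamma}\abs{\langle v_j\circ s^{-1},u\rangle}^2\geq E'\norm{u}^2
 \qquad\text{for all }u\in C_c^\infty(X).
\end{equation}
Then the part of the spectrum of $H$ in $[0,E]$ has at most $k$ connected components.
\end{prop}
\begin{proof}
Define $J\colon\ell^2(\Gamma)\otimes\C^k\to L^2(X)$ by $J(\delta_s\otimes e_j)=v_j\circ s^{-1}$. This map is $\Gamma$-equivariant. It is bounded because the supports of the translates have bounded overlap. We claim that
\begin{equation}\label{eq:inA}
 J^*F(H)J\in\mathcal A\qquad\text{for every }F\in C_0([0,\infty)).
\end{equation}
Indeed, $x\mapsto F(x^2)$ is a uniform limit of even functions with compactly supported Fourier transform. By the finite propagation speed of $\cos(t\sqrt H)$~\cite{CGT}, such a function of $\sqrt H$ enlarges supports only by a bounded distance. Its compression by $J$ is therefore a finitely supported convolution.

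Let $P$ be the spectral projection of $H$ for $[0,E]$. Since $E$ is not in the spectrum, $P$ is a continuous function of $H$, so $G:=J^*PJ\in\mathcal A$. Inequality~\eqref{eq:rank} extends to the form domain, and on the range of $P$ it gives
\[
 PJJ^*P\geq c\,P,\qquad c:=(E'-E)/C>0 .
\]
Hence $PJ$ maps onto the range of $P$, and the spectrum of $G$ lies in $\{0\}\cup[c,\infty)$. Let $G^{-1/2}\in\mathcal A$ be the inverse square root of $G$, extended by zero on its kernel. Then $W:=PJG^{-1/2}$ is a partial isometry with $WW^*=P$. It identifies $HP$ with the effective operator
\[
 H_{\mathrm{eff}}:=W^*HW=G^{-1/2}\,J^*HPJ\,G^{-1/2}\in\mathcal A .
\]

Suppose that the spectrum in $[0,E]$ has more than $k$ components. It can then be divided into $k+1$ disjoint non-empty compact sets, whose spectral projections $P_0,\dots,P_k$ are continuous functions of $H$. By~\eqref{eq:inA}, the operators
\[
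 W^*P_iW=G^{-1/2}J^*P_iJG^{-1/2}
\]
belong to $\mathcal A$. As $WW^*=P\geq P_i$, they are non-zero, mutually orthogonal projections. By faithfulness and (T), each has trace at least one. This contradicts $\tau(1)=k$.
\end{proof}

\section{The lowest band of a chain of wells}
Fix $n$ and $\eps$. The constants chosen before Section~\ref{sect:proof} depend only on these two numbers.

We begin with a single well. Let $h$ be the metric of $\Hy^n$ and $r$ the distance from a point. For $f_0>0$ and $R\geq2$ put
\[
 f(r):=f_0\,\xi(r/R),\qquad g_t:=\ue^{2tf(r)}h,\qquad t\in[0,1].
\]
The function $f(r)$ has $C^2$-norm at most $C_nf_0$, uniformly in $R$. By the formula for the curvature of a conformal metric, we can therefore fix $f_0$ so small that
\begin{equation}\label{eq:pinch}
 \abs{\sec_{g_t}+1}\leq\eps\qquad\text{for all }t\in[0,1]\text{ and }R\geq2 .
\end{equation}
The first Dirichlet eigenvalue $\lambda_1(B_{R/2})$ of a hyperbolic ball tends to $\Lambda$ as $R\to\infty$. We fix $R$ with $\ue^{-2f_0}\lambda_1(B_{R/2})<\Lambda$.

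Let $\mu_1(t)\leq\mu_2(t)$ be the first two min--max values of $g_t$. They are continuous in $t$, and $\mu_1(0)=\Lambda>\mu_1(1)$. The essential spectrum of $g_t$ is $[\Lambda,\infty)$, since it is unaffected by a change of metric on a compact set~\cite{DL}. The heat semigroup improves positivity, so an eigenvalue at the bottom of the spectrum is simple and has a positive eigenfunction~\cite[Theorem~XIII.44]{RS}.

Let $t_1>0$ be the smallest $t$ with $\mu_1(t)=\mu_1(1)$. Then $\mu_1(t_1)<\mu_2(t_1)\leq\Lambda$. By continuity we can choose $E$, $\zeta>0$ and $t_0\in(0,t_1)$ such that
\begin{equation}\label{eq:single}
 \mu_1(t)<E-2\zeta<E+2\zeta<\mu_2(t)\leq\Lambda\qquad\text{for all }t\in[t_0,t_1].
\end{equation}
The choice of $t_1$ ensures that $\mu_1(t_0)>\mu_1(t_1)$. We write
\[
 \mu_1(t_0)=c+d,\qquad\mu_1(t_1)=c-d,\qquad c,d>0 .
\]

Next we form a chain. Let $x_m$ be the point $z=m$ on the axis $\{\rho=0\}$. For $\ell\geq5R$ define
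\begin{equation}\label{eq:chain}
 g_{t,\ell}:=\exp\Big(2t\sum_{m\in\Z}f\big(\dist_{h_\ell}(\,\cdot\,,x_m)\big)\Big)\,h_\ell .
\end{equation}
This metric is $\gamma$-invariant and agrees with $h_\ell$ outside $T_{3R/4}$. On the $h_\ell$-ball of radius $\ell/2$ about each $x_m$ it is isometric to a single well $g_t$, so it satisfies~\eqref{eq:pinch}. The family $g_{t,\ell}$ is continuous in $(t,\ell)$, because the conformal factor is periodic in $z$ and trivial outside $T_R$.

\begin{prop}\label{prop:chain}
There are constants $\ell_0\geq5R$ and $C_0$ such that the following hold for $t\in[t_0,t_1]$ and $\ell\geq\ell_0$.
\begin{enumerate}
\item The set $B(t,\ell):=\sigma(g_{t,\ell})\cap[0,E+\zeta]$ is non-empty and lies within $C_0/\ell$ of $\mu_1(t)$.
\item Its edges $e_-(t,\ell):=\min B(t,\ell)$ and $e_+(t,\ell):=\max B(t,\ell)$ are continuous.
\item $e_-(t,\ell)<e_+(t,\ell)$.
\end{enumerate}
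\end{prop}
\begin{proof}
Take the standard partition at scale $\ell/5$ about the points $x_m$. The models are $g_t$ for the cut-offs at the wells and $\Hy^n$ for $\chi_0$. By Lemma~\ref{lem:loc} and~\eqref{eq:single}, every point of $B(t,\ell)$ is within $C_0/\ell$ of $\{\mu_1(t)\}\cup[E+2\zeta,\infty)$. If $C_0/\ell<\zeta$, it is thus within $C_0/\ell$ of $\mu_1(t)$.

Now apply Lemma~\ref{lem:loc} to the single well, at the same scale, with the chain and $\Hy^n$ as models. It shows that $\mu_1(t)$ is within $C_0/\ell$ of $\sigma(g_{t,\ell})\cup[\Lambda,\infty)$. Hence $B(t,\ell)$ is non-empty, which proves the first claim. In particular $E+\zeta\notin\sigma(g_{t,\ell})$, and the second claim follows from Lemma~\ref{lem:cont}.

If $e_-=e_+$, the bottom of the spectrum is an isolated point, and therefore a simple eigenvalue. Its positive normalised eigenfunction is then $\gamma$-invariant. This is impossible for a non-zero function in $L^2$.
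\end{proof}

We enlarge $\ell_0$ so that
\begin{equation}\label{eq:l0}
 C_0/\ell_0<\min\{\zeta,d/2\}\qquad\text{and}\qquad2\,(5C_n/\ell_0)^2\leq\zeta,
\end{equation}
where $C_n$ is the constant of Example~\ref{ex:part}. By compactness,
\[
 w_0:=\min_{t\in[t_0,t_1]}\big(e_+(t,\ell_0)-e_-(t,\ell_0)\big)>0 .
\]
Finally, put $\kappa:=1/c$ and choose $\delta>0$ with
\begin{equation}\label{eq:delta}
 c\delta<\min\{w_0,d/2\}.
\end{equation}
Note that $c(1+2\delta)<c+d<E-2\zeta$.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sect:proof}
Write $cK$ as the union of disjoint intervals $[a_j,b_j]\subset[c,c+c\delta]$, $1\leq j\leq k$, with $a_j<b_j$. We will construct a closed manifold $(M,g)$ with
\begin{equation}\label{eq:goal}
 \abs{\sec_g+1}\leq\eps\qquad\text{and}\qquad\sigma(\tilde g)\cap[0,E]=\bigcup_{j=1}^k[a_j,b_j].
\end{equation}
The metric $cg$ then has the required properties.

\medskip\noindent\emph{Step 1: the parameters.}
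Choose $\ell_1>\ell_0$ with $2C_0/\ell_1<b_j-a_j$ for all $j$. Let $Q:=[t_0,t_1]\times[\ell_0,\ell_1]$, and put $e:=(e_-,e_+)\colon Q\to\R^2$ and $y_j:=(a_j,b_j)$. By Proposition~\ref{prop:chain}, \eqref{eq:l0} and~\eqref{eq:delta}, the following inequalities hold on the four sides of $Q$:
\[
\begin{array}{ll@{\qquad}ll}
 t=t_0: & e_->c+d/2>a_j, & \ell=\ell_0: & e_+-e_-\geq w_0>b_j-a_j,\\[3pt]
 t=t_1: & e_-<c-d/2<a_j, & \ell=\ell_1: & e_+-e_-\leq2C_0/\ell_1<b_j-a_j .
\end{array}
\]
Let $p_*$ be the centre of $Q$. The linear homotopy from $\big(e_--a_j,\;e_+-e_--(b_j-a_j)\big)$ to the map $p\mapsto p_*-p$ has no zero on $\partial Q$. Hence $e$ has Brouwer degree $\pm1$ at $y_j$.

We use the maximum norm on all parameter and target spaces. Choose $\nu\in(0,\zeta)$ so small that $\abs{e-y_j}>\nu$ on $\partial Q$ for every $j$, and that the intervals
\[
 N_j:=[a_j-2\nu,\,b_j+2\nu]
\]
are pairwise disjoint. They lie below $E$. Define the open sets
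\[
 U_j:=\{p\in Q:\abs{e(p)-y_j}<\nu\},\qquad U:=U_1\times\dots\times U_k .
\]
By excision and the product formula for the degree, the map
\[
 \mathbf e(p_1,\dots,p_k):=(e(p_1),\dots,e(p_k))
\]
has degree $\pm1$ on $U$ at $\mathbf y:=(y_1,\dots,y_k)$. Moreover $\abs{\mathbf e-\mathbf y}=\nu$ on $\partial U$, and
\begin{equation}\label{eq:Bj}
 B(p_j)\subset[a_j-\nu,\,b_j+\nu]\qquad\text{for }p_j\in\overline{U_j}.
\end{equation}

\medskip\noindent\emph{Step 2: the metrics.}
Let $L>\ell_0$ be large. By Lemma~\ref{lem:tubes} there is a closed hyperbolic manifold $M=\Hy^n/\Gamma$ containing $k$ disjoint copies of $T_L/\langle\gamma\rangle$. For $\mathbf p=(p_1,\dots,p_k)\in\overline U$ we define two metrics on $M$, both hyperbolic outside the tubes. Inside the $j$-th tube, with $p_j=(t,\ell)$, they are as follows.
\begin{itemize}
\item The metric $g^0_{\mathbf p}$ equals $h_{\ell,L}$.
\item The metric $g_{\mathbf p}$ equals $g_{t,\ell}$ for $\rho\leq L/2$ and $h_{\ell,L}$ for $\rho\geq R$.
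\end{itemize}
The two descriptions of $g_{\mathbf p}$ agree on the overlap $R\leq\rho\leq L/2$. By Lemma~\ref{lem:stretch} and~\eqref{eq:pinch}, we have $\abs{\sec+1}\leq\eps$ for $g_{\mathbf p}$ when $L$ is large. The curvature of $g^0_{\mathbf p}$ is $-1+O(1/L)$. Since $E+2\zeta<\Lambda$, McKean's inequality~\eqref{eq:McKean} gives
\begin{equation}\label{eq:background}
 \sigma(\tilde g^0_{\mathbf p})\subset[E+2\zeta,\infty)
\end{equation}
for large $L$. These statements are uniform in $\mathbf p$ and do not depend on the choice of $M$. For fixed $L$ and $M$, the family $\tilde g_{\mathbf p}$ is continuous, because $M$ is compact.

\medskip\noindent\emph{Step 3: the edges.}
The tubes lift to a locally finite family of disjoint copies of $T_L$ in the universal cover $X$. Take the standard partition at scale $L/5$ about their axes. The model for a cut-off in a lift of the $j$-th tube is the chain with parameter $p_j$, and the model for $\chi_0$ is $\tilde g^0_{\mathbf p}$. By Lemma~\ref{lem:loc} and~\eqref{eq:background}, every point of $\sigma(\tilde g_{\mathbf p})\cap[0,E]$ is within $C_1/L$ of
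\[
 B(p_1)\cup\dots\cup B(p_k)\cup[E+\zeta,\infty),
\]
where $C_1$ depends only on $n$.

Conversely, apply Lemma~\ref{lem:loc} to the $j$-th chain, with the standard partition at scale $L/5$ about its axis, and with $\tilde g_{\mathbf p}$ and $\Hy^n$ as models. It shows that every point of $B(p_j)$ is within $C_1/L$ of $\sigma(\tilde g_{\mathbf p})\cup[\Lambda,\infty)$.

We now fix $L$ so large that, in addition, $C_1/L<\nu$. As $\nu<\zeta$, the two half-lines play no role in these estimates. With~\eqref{eq:Bj} we conclude that $\sigma(\tilde g_{\mathbf p})\cap[0,E]$ is the union of the $k$ non-empty compact sets
\[
 \Sigma_j(\mathbf p):=\sigma(\tilde g_{\mathbf p})\cap N_j,
\]
that $\Sigma_j(\mathbf p)$ lies in the interior of $N_j$, and that
\[
 \abs{\min\Sigma_j(\mathbf p)-e_-(p_j)}<\nu,\qquad\abs{\max\Sigma_j(\mathbf p)-e_+(p_j)}<\nu .
\]
By Lemma~\ref{lem:cont}, the map $\mathbf p\mapsto\big(\min\Sigma_j(\mathbf p),\max\Sigma_j(\mathbf p)\big)_{j\leq k}$ is continuous on $\overline U$. It differs from $\mathbf e$ by less than $\nu$, so it too has degree $\pm1$ at $\mathbf y$. Hence there is a $\mathbf p\in U$ with
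\begin{equation}\label{eq:edges}
 \min\Sigma_j(\mathbf p)=a_j,\qquad\max\Sigma_j(\mathbf p)=b_j\qquad\text{for all }j .
\end{equation}
Let $g:=g_{\mathbf p}$ for this parameter.

\medskip\noindent\emph{Step 4: absence of further gaps.}
Each tube in $M$ contains exactly one well. The centres of the wells in $X$ therefore form $k$ free $\Gamma$-orbits. Take the standard partition at scale $\ell_0/5$ about these centres. Since $L>\ell_0$, the model for each cut-off $\chi_i$ at a well is a single well $g_t$ with $t\in[t_0,t_1]$. The model for $\chi_0$ is $\tilde g^0_{\mathbf p}$.

Let $\phi_i$ be the positive normalised ground state of the model for $\chi_i$. For $u\in C_c^\infty(X)$, the spectral theorem, \eqref{eq:single} and~\eqref{eq:background} give
\[
 q(\chi_iu)\geq(E+2\zeta)\big(\norm{\chi_iu}^2-\abs{\langle\chi_i\phi_i,u\rangle}^2\big),
 \qquad q(\chi_0u)\geq(E+2\zeta)\norm{\chi_0u}^2 .
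\]
Inserting this in~\eqref{eq:IMS} and using~\eqref{eq:l0}, we obtain
\[
 q(u)+(E+2\zeta)\sum_{i\in I}\abs{\langle\chi_i\phi_i,u\rangle}^2\geq(E+\zeta)\norm{u}^2 .
\]
The functions $\chi_i\phi_i$ are radial about their centres, so they are the $\Gamma$-translates of $k$ functions in $C_c^\infty(X)$. Also $E\notin\sigma(\tilde g)$ by Step~3. Proposition~\ref{prop:eff} now shows that $\sigma(\tilde g)\cap[0,E]$ has at most $k$ components.

This set is the disjoint union of the $k$ non-empty compact sets $\Sigma_j(\mathbf p)$, so each of them is connected. By~\eqref{eq:edges}, $\Sigma_j(\mathbf p)=[a_j,b_j]$. This proves~\eqref{eq:goal}, and hence the theorem.\hfill$\square$

\subsection{The width of the gaps}
To obtain wide gaps we use a well that is almost flat and is surrounded by strongly negative curvature. The surrounding region then imposes an approximate Dirichlet condition.

\begin{proof}[Proof of Theorem~\ref{thm:wide}]
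For $A\geq2$ let
\[
 F_0(r):=A\sinh(r/A),\qquad F_1(r):=A^{-1}\sinh\big(A(r-r_A)\big),
\]
where $r_A$ is determined by $F_1(1)=F_0(1)$. Then
\[
 F_1'(1)=\sqrt{1+A^2F_0(1)^2}>A>F_0'(1).
\]
The function that equals $F_0$ on $[0,1]$ and $F_1$ on $[1,\infty)$ thus has a convex corner at $r=1$. Smooth it within $\abs{r-1}<A^{-2}$ to a function $F$ with $F''>0$ on $(0,\infty)$. The metric
\[
 g^A:=\ud r^2+F(r)^2g_{S^{n-1}}
\]
on $\R^n$ is smooth and complete. Its sectional curvatures are convex combinations of $-F''/F$ and $(1-F'^2)/F^2$, so they are negative. Outside the ball $\Omega_A:=\{r<1+A^{-2}\}$, it is isometric to the exterior of a ball in the space of constant curvature $-A^2$. Since $F$ is increasing and $F_1(1+A^{-2})\to1$, we have $F(r)/r\to1$ uniformly on $\Omega_A$ as $A\to\infty$.

Put $\alpha:=(n-1)A/2$. Outside $\Omega_A$ we have $\Delta r=(n-1)F'/F\geq2\alpha$. Expanding $\int\abs{\partial_ru+\alpha u}^2\geq0$ over this region and integrating by parts gives
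\[
 \int_{\R^n\setminus\Omega_A}\abs{\ud u}^2\geq\alpha\int_{\partial\Omega_A}\abs{u}^2+\alpha^2\int_{\R^n\setminus\Omega_A}\abs{u}^2 .
\]
Hence the $i$-th min--max value of $g^A$ is at least the smaller of $\alpha^2$ and the $i$-th Robin eigenvalue of $\Omega_A$ with parameter $\alpha$. It is at most the $i$-th Dirichlet eigenvalue of $\Omega_A$. After a dilation, the metric on $\Omega_A$ converges uniformly to that of the Euclidean unit ball. Robin eigenvalues converge to Dirichlet eigenvalues as the parameter tends to infinity. Both bounds therefore tend to the $i$-th Dirichlet eigenvalue of the unit ball, counted with multiplicity.

We can thus fix $A$ with $A^2\Lambda>\beta_{N+1}+\eta$ such that
\[
 \sigma(g^A)\subset\bigcup_{j=1}^N\big(\beta_j-\tfrac\eta2,\beta_j+\tfrac\eta2\big)\cup\big(\beta_{N+1}-\tfrac\eta2,\infty\big),
\]
and each of the first $N$ intervals meets $\sigma(g^A)$.

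By residual finiteness, there are closed manifolds of constant curvature $-A^2$ that contain an embedded ball of any given radius $3S$. In such a manifold, replace the concentric ball of radius $1+A^{-2}-r_A$ by $(\Omega_A,g^A)$. The result is a closed negatively curved manifold $(M,g)$.

On its universal cover, take the partition of Example~\ref{ex:part} at scale $S$ about the lifts of the ball. It has $\theta=O(1/S)$, with a constant that now depends on $A$. The models are $g^A$ and the space of constant curvature $-A^2$, whose spectrum is $[A^2\Lambda,\infty)$. Lemma~\ref{lem:loc} applies to $\tilde g$ with these models, and to $g^A$ with $\tilde g$ in place of the first model. For large $S$ it shows that every point of either spectrum below $\beta_{N+1}+\eta/2$ is at distance less than $\eta/2$ from the other spectrum. This proves the theorem.
\end{proof}

The upper bound rests on two competing facts. Functions of low energy cannot concentrate in a thin spherical shell, but a wide gap would force some of them to do so.

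\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $r$ be the distance from a point and let $P$ be the spectral projection for $[0,a]$. In polar coordinates the volume density is non-decreasing along rays. For $u\in C_c^\infty(X)$ and $s>0$ it follows that
\[
 \int_{\{r=s\}}\abs{u}^2\leq2\int_{\{r>s\}}\abs{u}\,\abs{\partial_ru}\leq2\norm{u}\,\norm{\ud u}.
\]
Fix $w>0$ and, for $s\in\R$, let $Z_s:=\{s<r<s+w\}$. Integration gives $\int_{Z_s}\abs{u}^2\leq2w\norm{u}\norm{\ud u}$, and this extends to the form domain. On the range of $P$ we have $\norm{\ud u}\leq\sqrt a\,\norm{u}$, so
\begin{equation}\label{eq:shell}
 \norm{1_{Z_s}P}^2\leq2w\sqrt a .
\end{equation}

Let $\eta>0$ and choose $v\in C_c^\infty(X)$ with $\norm{v}=1$ and $q(v)\leq\lambda_0+\eta$. Put
\[
 \chi_s:=\sqrt{2/w}\,\sin\big(\pi(r-s)/w\big)\,1_{Z_s}.
\]
Then $\int_\R\chi_s^2\,\ud s=1$ and $\int_\R\abs{\ud\chi_s}^2\,\ud s=\pi^2/w^2$ almost everywhere on $X$. Consequently
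\[
 \int_\R\norm{\chi_sv}^2\,\ud s=1,\qquad\int_\R q(\chi_sv)\,\ud s=q(v)+\pi^2/w^2 .
\]
For some $s$ there is therefore a normalised function $\phi$ in the form domain that vanishes outside $Z_s$ and satisfies $q(\phi)\leq\lambda_0+\eta+\pi^2/w^2$. On the other hand,
\[
 q(\phi)\geq\lambda_0+(b-\lambda_0)\norm{(1-P)\phi}^2,
\]
and $\norm{P\phi}^2\leq2w\sqrt a$ by~\eqref{eq:shell}. Adding the bounds for $\norm{P\phi}^2$ and $\norm{(1-P)\phi}^2$ and letting $\eta\to0$, we find
\[
 1\leq2w\sqrt a+\frac{\pi^2}{w^2(b-\lambda_0)}\qquad\text{for every }w>0 .
\]
This forces $a>0$. The choice $w=1/(3\sqrt a)$ gives $b-\lambda_0\leq27\pi^2a$.
\end{proof}

\end{document}
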